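\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{rem}{Remark}
\newcommand{\R}{\mathbb R}
\renewcommand{\S}{\mathbb S}
\newcommand{\D}{D\hskip-2.8mm/\hskip.6mm}
\newcommand{\ds}{\partial\hskip-2.2mm/\hskip.3mm}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\res}{\,\llcorner\,}

\begin{document}
\title[Energy identities in higher dimensions]{Energy Identities for Dirac-Harmonic Maps in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the energy identity for stationary Dirac-harmonic maps from a spin manifold of any dimension $m\ge3$ into any closed manifold, when the spinors are bounded in $L^p$ for some $p>4$. The exponent is optimal. For $p=4$, where the identity is known on surfaces, it fails in every dimension $m\ge3$, already for smooth solutions with target $\S^2$.
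\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be an $m$-dimensional Riemannian spin manifold with spinor bundle $\Sigma M$, and let $N$ be a closed Riemannian manifold. A Dirac-harmonic map is a pair consisting of a map $\phi:M\to N$ and a section $\psi$ of $\Sigma M\otimes\phi^{-1}TN$ which is critical for
\[
L(\phi,\psi)=\int_M\big(|d\phi|^2+\la\psi,\D\psi\ra\big),
\]
where $\D$ is the Dirac operator along $\phi$. These pairs were introduced by Chen, Jost, Li and Wang \cite{CJLW1}. For $m=2$ and $N$ a round sphere, the same authors proved in \cite{CJLW2} that weak solutions are smooth. They also proved the energy identity: along a sequence of solutions with $\int_M(|d\phi_k|^2+|\psi_k|^4)$ bounded, all the energy lost in the weak limit is carried by finitely many Dirac-harmonic spheres.

In this paper we determine for which dimensions and which $L^p$ bounds on the spinors the energy identity is true. Let $m\ge3$, and let $(\phi_k,\psi_k)$ be stationary (for instance smooth) Dirac-harmonic maps with
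\begin{equation}\label{bound}
\sup_k\int_M\big(|d\phi_k|^2+|\psi_k|^p\big)<\infty .
\end{equation}
Our main result, Theorem \ref{main}, says that if $p>4$ and $N$ is arbitrary, then along a subsequence
\[
|d\phi_k|^2dv_g\rightharpoonup|d\phi|^2dv_g+\theta\,\cH^{m-2}\res S,\qquad
\theta(x)=\sum_{l}E(\sigma^l)\quad\text{for a.e. }x\in S .
\]
Here $S$ is rectifiable, the $\sigma^l$ are finitely many bubbles at $x$, and $E(\sigma)=\int_{\S^2}|d\sigma|^2$. No spinor energy is lost. Theorem \ref{counter} shows that for $p=4$ the identity is false in every dimension $m\ge3$, even for smooth solutions from a closed manifold to $\S^2$. Together with the known result on surfaces, this gives a complete answer for $p\ge4$: \emph{the energy identity holds for all targets under \eqref{bound} if and only if $p>4$ or $m=2$.}

The main difficulty is that the spinor contributes a term without sign to the monotonicity formula. For $p$ close to $4$ this term is controlled only at some points, and the others may be dense. We therefore have neither uniform Morrey bounds nor an $\ve$-regularity theorem. In Section 2 we prove instead a higher integrability estimate outside a set of small energy. In Section 3 we exclude energy on necks by counting it in two ways. Slicing shows that the density $\theta$ equals the bubble energy plus the neck energy. The monotonicity formula shows that $\theta$ is at least the bubble energy plus \emph{twice} the neck energy. The counterexample is constructed in Section 4.

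On surfaces, the energy identity of \cite{CJLW2} was extended to general targets by Zhao \cite{Zhao}; for refinements see \cite{Zhu}, \cite{Liu} and \cite{JLZ}. For $m\ge3$, Wang and Xu \cite{WX} introduced stationary Dirac-harmonic maps. They proved a monotonicity formula and partial regularity when $\nabla\psi\in L^t$ with $t>2m/3$, a condition which implies $\psi\in L^p$ for some $p>2m$; see also \cite{JWZ}. We know of no earlier energy identity for Dirac-harmonic maps with $m\ge3$. For harmonic maps, that is for $\psi=0$, rectifiability of the defect measure is due to Lin \cite{Lin}. The energy identity is due to Lin and Rivi\`ere \cite{LR} for spheres and to Naber and Valtorta \cite{NV} for general targets, and related Hessian estimates have recently appeared in \cite{W21} and \cite{Hess}. Our proof does not use the theorem of \cite{NV} and contains it as a special case. We take the choice of good slices from \cite{Lin} and \cite{LR}, and the induction on bubbles from Ding and Tian \cite{DT}. The factor two above is a higher-dimensional form of the balance between radial and angular energy used in \cite{DT}.

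\section{Small energy estimates for Dirac-harmonic maps}

From now on $m\ge3$ and $n=m-2$, and $\omega_n$ is the volume of the unit ball of $\R^n$. We embed $N$ isometrically in $\R^K$, with second fundamental form $A$. The Euler--Lagrange equations of $L$ are
\begin{equation}\label{EL}
\D\psi=0,\qquad \tau(\phi):=\Delta_g\phi+A(\phi)(d\phi,d\phi)=\mathcal R(\phi,\psi),
\end{equation}
where $\mathcal R$ is linear in $d\phi$ and quadratic in $\psi$, with coefficients given by the curvature of $N$. Regarding $\psi$ as a $K$-tuple of ordinary spinors, we have (see \cite{CJLW2})
\begin{equation}\label{growth}
|\ds\psi|\le C|d\phi||\psi|,\qquad|\mathcal R(\phi,\psi)|\le C|\psi|^2|d\phi| .
\end{equation}
For a map $u$, a compactly supported Lipschitz vector field $X$ and a local orthonormal frame $e_\alpha$, put
\[
\mathcal S(u,X)=\int\Big(|du|^2\dv X-2\la du(e_\alpha),du(\nabla_{e_\alpha}X)\ra\Big)dv_g .
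\]
A weak solution of \eqref{EL} with $\phi\in W^{1,2}_{loc}$ and $\psi\in W^{1,4/3}_{loc}\cap L^4_{loc}$ is \emph{stationary} if its stress-energy tensor is weakly divergence free \cite{WX}. Smooth solutions are stationary. We use only the consequence
\[
|\mathcal S(\phi,X)|\le C\int|\psi||\nabla\psi||\nabla X|\,dv_g .
\]

\begin{defi}
Fix $q\in(1,2)$. A triple $(u,h,g)$, consisting of a $W^{1,2}$ map $u$ into $N$, a function $h\ge0$ in $L^q_{loc}$ and a smooth metric $g$, is \emph{admissible} if $\tau(u)$ is a function and
\begin{equation}\label{adm}
|\tau(u)|\le h,\qquad|\mathcal S(u,X)|\le\int h|\nabla X|\,dv_g\quad\text{for all }X .
\end{equation}
\end{defi}

Suppose that \eqref{bound} holds with $4<p<\infty$. By \eqref{growth} and the elliptic estimate for $\ds$, the $\psi_k$ are bounded in $W^{1,2p/(p+2)}_{loc}$. Hence $(\phi_k,h_k,g)$ is admissible with
\begin{equation}\label{hk}
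h_k=C\big(|\psi_k|^2|d\phi_k|+|\psi_k||\nabla\psi_k|+|\psi_k|^4\big)\ \text{ bounded in }L^q_{loc},\qquad q=\frac{2p}{p+4}>1 .
\end{equation}

We work in coordinates, with Euclidean balls $B_r(x)$, and write $e=|\nabla u|^2$ and $[g]=\|g-g_{\rm eucl}\|_{C^2}$. The rescaled triple $(u(x+r\,\cdot),r^2h(x+r\,\cdot),g(x+r\,\cdot))$ is again admissible. Rescaling multiplies $\int e$ by $r^{-n}$ and $\int h^q$ by $r^{2q-m}$. We fix
\[
1<s<\min\{q,\ m/2,\ m/n\},\qquad\gamma=2-2s/q>0 ;
\]
note that $s<2$. Constants depend on $m,N,q,s$ unless indicated otherwise. With $\varrho$ the $g$-distance from $x$, let
\[
\Theta(x,r)=\frac1{\omega_nr^n}\int_{\varrho<r}|du|^2dv_g .
\]

\begin{lem}\label{monlem}
Let $(u,h,g)$ be admissible on $B_{2R}(x)$, with $[g]$ small and $0<r<R\le1$. Then
\begin{multline}\label{mon}
\Big|\Theta(x,R)-\Theta(x,r)-\frac2{\omega_n}\int_{r<\varrho<R}\frac{|\partial_\varrho u|^2}{\varrho^n}dv_g\Big|\\
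\le C\int_{\varrho<R}\frac{h\,dv_g}{\max(\varrho,r)^n}+C[g]R^2\sup_{r\le t\le R}\Theta(x,t).
\end{multline}
If $\int_{B_t(x)}h^q\le\eta t^{m-2s}$ for $r\le t\le2R$, then the first term on the right is at most $C\eta^{1/q}R^\gamma$, and
\begin{equation}\label{mon2}
\Theta(x,r)\le(1+CR^2)\Theta(x,R)+C\eta^{1/q}R^\gamma .
\end{equation}
\end{lem}

\begin{proof}
For \eqref{mon}, insert $X=(\max(\varrho,r)^{-n}-R^{-n})_+\,\varrho\nabla\varrho$ in \eqref{adm} and use $|\nabla^2(\varrho^2/2)-g|\le C[g]\varrho^2$. Under the additional hypothesis, H\"older's inequality gives $t^{-n}\int_{B_t(x)}h\le C\eta^{1/q}t^\gamma$, which we sum over dyadic $t$. To obtain \eqref{mon2}, apply \eqref{mon} with every inner radius in $[r,R]$ and absorb the supremum.
\end{proof}

The following theorem replaces $\ve$-regularity. For related estimates under a smallness assumption on all balls, see Moser \cite{Mo}.

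\begin{thm}\label{small}
There is $\ve_0>0$ with the following property. Let $(u,h,g)$ be admissible on $B_4$, and suppose that $[g]$, $E_0=\int_{B_4}e$ and $H=\int_{B_4}h^q$ are at most $\ve_0$. Then there is an open set $O$ such that
\[
\int_Oe\le CH,\qquad\|e\|_{L^s(B_1\setminus O)}\le C\big(E_0+H^{1/q}\big).
\]
\end{thm}

We first prove a linear estimate. For functions on $\R^m$ put
\[
\|F\|_*=\sup_{x,r}\Big(r^{2s-m}\int_{B_r(x)}|F|^s\Big)^{1/s},\qquad
\|V\|_\sharp=\sup_{x,r}\Big(r^{-n}\int_{B_r(x)}|V|^2\Big)^{1/2}.
\]

\begin{lem}\label{linear}
Let $w$, $F_1$, $F_2$ and the $\mathfrak{so}(K)$-valued one-form $\Omega$ be supported in $\overline{B}_2$, and let
\[
-\Delta_gw=\Omega\cdot\nabla w+F_1+F_2 ,
\]
where the dot is the product given by $g$. Assume that $\|\nabla w\|_\sharp$, $\|F_1\|_*$ and $\|F_2\|_*$ are finite. If $\ve=[g]+\|\Omega\|_\sharp$ is sufficiently small, where $[g]$ is taken on $B_4$, then
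\begin{equation}\label{lin}
\|\nabla w\|_{L^{2s}}\le C\|F_1\|_{L^2}+C\big(\|F_2\|_{L^s}\|F_2\|_*\big)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
We modify $g$ outside $B_3$ so that it is Euclidean outside $B_4$.

\emph{A particular solution.} Let $\Gamma=(-\Delta)^{-1}$ on $\R^m$ and let $I_1$ be the Riesz potential of order one. We use the Fefferman--Phong inequality in the form
\[
\|V\,I_1F\|_{L^t}\le C_t\|V\|_\sharp\|F\|_{L^t},\qquad1<t<2;
\]
see \cite{SST}. Together with the Calder\'on--Zygmund inequality, it shows that
\[
\mathcal KF=\Omega\cdot\nabla\Gamma F+(\Delta_g-\Delta)\Gamma F
\]
has norm at most $C_t\ve$ on $L^t$. The same holds for the norm $\|\cdot\|_*$. Indeed, if $F$ vanishes on $B_{2r}(x)$, then $rI_1|F|+r^2|\nabla^2\Gamma F|\le C\|F\|_*$ on $B_r(x)$, and the part of $F$ in $B_{2r}(x)$ is covered by the $L^s$ estimate.

Define $s_1\in(1,2)$ by $1/s_1=1/(2s)+1/m$. For small $\ve$ the series $F_i^*=\sum_{j\ge0}\mathcal K^jF_i$ converge in $L^s$ and in $\|\cdot\|_*$, and for $i=1$ also in $L^{s_1}$. The function $v=\Gamma(F_1^*+F_2^*)$ solves the same equation as $w$.

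Let $\mathcal M$ be the maximal operator. For all $\delta>0$ we have $I_1|F|\le C\delta\mathcal MF+C\delta^{-1}\|F\|_*$. Optimizing in $\delta$, as in Hedberg's inequality, gives $\|I_1|F|\|_{L^{2s}}^2\le C\|F\|_*\|F\|_{L^s}$. We apply this to $F_2^*$, and the bound $I_1:L^{s_1}\to L^{2s}$ to $F_1^*$. It follows that $v$ satisfies \eqref{lin}. Splitting at $B_{2r}(x)$ as before also gives $\|\nabla v\|_\sharp<\infty$.

\emph{Uniqueness.} It remains to show that $w_0=w-v$, which solves $-\Delta_gw_0=\Omega\cdot\nabla w_0$ on $\R^m$, is constant. We follow Rivi\`ere and Struwe \cite{RS}, with the minimizing gauge of \cite{He} and \cite{Sch}. Fix $1<t<m/(m-1)$ and put
\[
\Phi=\sup_{x,r}\Big(r^{t-m}\int_{B_r(x)}|\nabla w_0|^t\Big)^{1/t}<\infty,
\]
so that $\|w_0\|_{BMO}\le C\Phi$. Take any ball and rescale it to $B_1$; only the $C^0$ smallness of $g-g_{\rm eucl}$ will be used. Let $P\in W^{1,2}(B_1,SO(K))$ minimize $\int_{B_1}|\Omega^P|^2dv_g$, where $\Omega^P=P^{-1}\nabla P+P^{-1}\Omega P$. Then $\|\nabla P\|_{L^2}+\|\Omega^P\|_{L^2}\le C\ve$. The extension of $\Omega^P$ by zero is $g$-divergence free, and
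\[
-\dv_g(P^{-1}\nabla w_0)=\Omega^P\cdot P^{-1}\nabla w_0 .
\]
Test with $\varphi\in C_c^\infty(B_1)$ and move the derivative on the right from $w_0$ to $P^{-1}\varphi$. The div-curl lemma of \cite{CLMS} and Hardy--BMO duality bound the result by
\[
C\|\Omega^P\|_{L^2}\|\nabla(P^{-1}\varphi)\|_{L^2}\|w_0\|_{BMO}\le C\ve\Phi\|\nabla\varphi\|_{L^{t'}},
\]
since $t'>m$. (To justify the integration by parts, truncate $w_0$ first.)

Let $\tilde w=P^{-1}(w_0-\bar w_0)$, where $\bar w_0$ is the mean on $B_1$. The John--Nirenberg inequality gives $\|\nabla\tilde w-P^{-1}\nabla w_0\|_{L^t}\le C\ve\Phi$. Hence $\|\Delta\tilde w\|_{W^{-1,t}(B_1)}\le C\ve\Phi$, and $\tilde w$ is within $C\ve\Phi$ of a harmonic function in $W^{1,t}(B_1)$. For $\delta<1/2$ it follows that
\[
\Big(\delta^{t-m}\int_{B_\delta}|\nabla w_0|^t\Big)^{1/t}\le(C\delta+C_\delta\ve)\Phi .
\]
The ball was arbitrary. Choosing first $\delta$ and then $\ve$ small, we get $\Phi\le\Phi/2$.
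\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Let $\eta$ be small, to be fixed below, and let $\ve_0$ be much smaller than $\eta$. For $x\in B_2$ let $r(x)$ be the largest $t\in[0,1]$ with $\int_{B_t(x)}h^q\ge\eta t^{m-2s}$. Then $r(x)\le1/100$, and \eqref{mon2} gives
\begin{equation}\label{stop}
\int_{B_t(x)}e\le C\eta^{1/q}t^n\qquad\text{for }r(x)\le t\le1 .
\end{equation}
By Vitali's lemma there are disjoint balls $B_{r_i}(x_i)$, with $r_i=r(x_i)>0$, such that $r(x)=0$ on $Z=B_2\setminus\bigcup_iB_{5r_i}(x_i)$. Put $O=\bigcup_iB_{6r_i}(x_i)$. Since $\sum r_i^n\le\sum r_i^{m-2s}\le H/\eta$, the first assertion follows from \eqref{stop}.

Let $\beta=\sum_ir_i^{-1}1_{B_{6r_i}(x_i)}$. By disjointness, a point lies in boundedly many of the balls $B_{6r_i}(x_i)$ with $r_i$ in a given dyadic interval. Therefore $\beta^t\le C_t\sum_ir_i^{-t}1_{B_{6r_i}(x_i)}$ for $t\ge1$. With \eqref{stop} we get
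\begin{equation}\label{beta1}
\int\big(\beta^{2}+\beta|\nabla u|\big)^s\le C\sum_ir_i^{m-2s}\le CH/\eta .
\end{equation}
Moreover,
\begin{equation}\label{beta2}
\int_{B_t(x)}\big(\beta^{2}+\beta|\nabla u|\big)^s\le Ct^{m-2s}\qquad\text{for }x\in Z,\ t\le1/8 .
\end{equation}
Indeed, the balls with $r_i>t$ contribute at most $C/t$ to $\beta$. The other relevant balls lie in $B_{8t}(x)$, so they satisfy $\sum r_i^{m-2s}\le\eta^{-1}\int_{B_{8t}(x)}h^q\le(8t)^{m-2s}$.

Take standard cut-off functions $\chi_i$, equal to $1$ on $B_{5r_i}(x_i)$ and supported in $B_{6r_i}(x_i)$. Let $\zeta=\vartheta(\sum\chi_i)$, where $\vartheta$ is smooth, $\vartheta(0)=1$ and $\vartheta=0$ on $[1,\infty)$. Then $|\nabla\zeta|\le C\beta$ and $|\nabla^2\zeta|\le C\beta^2$. Let $\chi\in C_c^\infty(B_2)$ equal $1$ on $B_1$, and put $w=\chi\zeta(u-\bar u)$, where $\bar u$ is the mean of $u$ on $B_4$.

As in \cite{RS}, we have $A(u)(du,du)=\Omega\cdot\nabla u$ with $\Omega$ antisymmetric and $|\Omega|\le C|\nabla u|$. Since $u$ is bounded and $\chi\zeta$ vanishes outside $Z$, the product rule gives
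\begin{gather*}
-\Delta_gw=(1_Z\Omega)\cdot\nabla w+F_1+F_2,\\
|F_1|\le C(|\nabla u|+|u-\bar u|)1_Z,\qquad|F_2|\le C(h+\beta^2+\beta|\nabla u|)1_Z .
\end{gather*}
By \eqref{stop}, $\|1_Z\Omega\|_\sharp\le C\eta^{1/(2q)}$, and we fix $\eta$ so that Lemma \ref{linear} applies. By \eqref{stop}, \eqref{beta1}, \eqref{beta2} and the fact that $r(x)=0$ on $Z$, the norms $\|\nabla w\|_\sharp$, $\|F_1\|_*$ and $\|F_2\|_*$ are at most $C$. Also $\|F_1\|_{L^2}^2\le CE_0$ and $\|F_2\|_{L^s}\le CH^{1/q}$. Since $\nabla w=\nabla u$ a.e.\ on $B_1\setminus O$, the second assertion follows from \eqref{lin}.
\end{proof}

\begin{cor}\label{compact}
Let $(u_k,h_k,g_k)$ satisfy the hypotheses of Theorem \ref{small}.

{\rm(a)} If $u_k\rightharpoonup u$ in $W^{1,2}(B_4)$, then
\[
\limsup_k\int_{B_1}|\nabla u_k-\nabla u|^2\le C\limsup_k\int_{B_4}h_k^q .
\]

{\rm(b)} If $[g_k]\to0$, $\delta_k\to0$ and $\int_{B_4}e_k+\|h_k\|_{L^q(B_4)}\le C\delta_k^2$, then a subsequence of $(u_k-\bar u_k)/\delta_k$ converges strongly in $W^{1,2}(B_1)$ to a harmonic function.
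\end{cor}

\begin{proof}
In (a), $\Delta_{g_k}u_k$ is bounded in $L^1$, so $\nabla u_k\to\nabla u$ in measure on $B_1$. The functions $e_k1_{B_1\setminus O_k}$ are equi-integrable by Theorem \ref{small}, and the claim follows. In (b) the same argument applies to the normalized maps, because their $g_k$-Laplacians are $O(\delta_k)$ in $L^1$ and $\delta_k^{-2}\int_{O_k}e_k\le C\delta_k^{2q-2}\to0$.
\end{proof}

\section{Energy identities}

Let $S\subset M$ be $n$-rectifiable, with approximate tangent plane $T_xS$ at $x$. Use normal coordinates $(y,z)\in T_xS\times(T_xS)^\perp=\R^n\times\R^2$. We say that nonconstant harmonic maps $\sigma^1,\dots,\sigma^L:\S^2=\R^2\cup\{\infty\}\to N$ are \emph{distinct bubbles of $(u_k)$ at $x$} if, along a subsequence, there are points $(y_k,z_k^l)\to0$ and radii $r_k^l\to0$ such that
\[
u_k(y_k+r_k^ly,\,z_k^l+r_k^lz)\to\sigma^l(z)
\]
in $W^{1,2}_{loc}$ away from finitely many planes parallel to $T_xS$, and
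\[
r_k^l/r_k^j+r_k^j/r_k^l+|z_k^l-z_k^j|/r_k^l\to\infty\qquad\text{for }l\ne j .
\]

\begin{thm}[Energy identities]\label{main}
Let $M$ be a Riemannian spin manifold of dimension $m\ge3$, without boundary but not necessarily compact, and let $N$ be a closed Riemannian manifold. Let $(\phi_k,\psi_k)$ be stationary Dirac-harmonic maps satisfying \eqref{bound} for some $p>4$. Then a subsequence converges weakly to a weakly Dirac-harmonic map $(\phi,\psi)$, and $\psi_k\to\psi$ strongly in $L^4_{loc}$. Moreover, there is an $(m-2)$-rectifiable set $S$ with $\cH^{m-2}(S)<\infty$ such that
\begin{equation}\label{defect}
|d\phi_k|^2dv_g\rightharpoonup|d\phi|^2dv_g+\theta\,\cH^{m-2}\res S .
\end{equation}
For $\cH^{m-2}$-a.e.\ $x\in S$ there are finitely many distinct bubbles $\sigma^1,\dots,\sigma^L$ at $x$ with
\begin{equation}\label{identity}
\theta(x)=\sum_{l=1}^LE(\sigma^l).
\end{equation}
The correspondingly rescaled spinors tend to zero in $L^4_{loc}$.
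\end{thm}

We prove \eqref{defect} and \eqref{identity} for any admissible triples $(u_k,h_k,g)$ with bounded energy and with $h_k$ bounded in $L^q_{loc}$. Passing to a subsequence, we have
\[
u_k\rightharpoonup u,\qquad|du_k|^2dv_g\rightharpoonup\mu=|du|^2dv_g+\nu,\qquad h_k^qdv_g\rightharpoonup\lambda .
\]

\begin{lem}\label{rect}
We have $\nu=\theta\,\cH^n\res S$ with $S$ rectifiable and $0<\theta<\infty$. For $\cH^n$-a.e.\ $x\in S$, a subsequence can be rescaled in normal coordinates at $x$, by radii tending to zero, so that on all compact subsets of $\R^n\times\R^2$
\begin{equation}\label{flat}
[g_k]\to0,\qquad\int h_k^q\to0,\qquad\mu_k:=e_k\,dx\rightharpoonup\theta(x)\,\cH^n\res(\R^n\times\{0\}).
\end{equation}
\end{lem}

\begin{proof}
The statement is local, so we work in a chart with $[g]$ small. Let $G$ be the set of points $x$ with $\sup_{t\le1}t^{2s-m}\lambda(B_t(x))<\infty$. For $x\in G$ we may let $k\to\infty$ in \eqref{mon2}. Hence the $n$-density $\theta(x)$ of $\mu$, taken with geodesic balls, exists and is finite.

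For $x\notin G$ and large $\eta$, let $r(x)>0$ be the largest $t\le1$ with $\lambda(B_t(x))\ge\eta t^{m-2s}$. By \eqref{mon2}, $\mu(B_{5r(x)}(x))\le C\eta^{1/q}r(x)^n$. Vitali's lemma shows that the complement of $G$ has $\mu$-measure at most $C\eta^{1/q-1}$, where $C$ now also depends on the masses of $\mu$ and $\lambda$. Thus $\mu$ is carried by $G$.

For $x\in G$ we have $r^{2q-m}\lambda(B_{5r}(x))\to0$ as $r\to0$. If also $\theta(x)=0$, then Corollary \ref{compact}(a) gives
\[
\nu(B_r(x))\le Cr^{2q-2}\lambda(B_{5r}(x))\qquad\text{for all small }r .
\]
Cover the set where this holds for all $r<1/j$ by balls of a common radius $r$ with bounded overlap, and let $r\to0$. We find that this set is $\nu$-null. So $\nu$ is carried by $S=\{x\in G:\theta(x)>0\}$.

The set $S$ is $\sigma$-finite for $\cH^n$, hence Lebesgue null, and so $\nu=\mu\res S$. By differentiation of measures, $\nu$ has density $\theta\in(0,\infty)$ at $\nu$-almost every point. Preiss' theorem \cite{Pr} states that a Radon measure with this property has the form $\theta\,\cH^n\res S$ with $S$ rectifiable. At almost every $x\in S$ the blow-ups of $\mu$ then converge to $\theta(x)\cH^n\res T_xS$, and a diagonal argument gives \eqref{flat}.
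\end{proof}

\begin{pro}\label{key}
Let $(u_k,h_k,g_k)$ be admissible triples, on domains exhausting $\R^n\times\R^2$, which satisfy \eqref{flat} with a constant $\theta>0$. Then $\theta=\sum_{l=1}^LE(\sigma^l)$ for finitely many distinct bubbles, whose centers are bounded and whose radii tend to zero.
\end{pro}

\begin{proof}
Fix $\ve_1>0$ such that $4^n\omega_n\ve_1\le\ve_0/2$ and every nonconstant harmonic sphere in $N$ has energy at least $\ve_1$ (see \cite{SU}).

\medskip\noindent\emph{Step 1: Good slices.}
Insert $X=\chi\cdot(0,z)$ in \eqref{adm}, where $\chi$ is a cut-off function. Since $|z|e_k\to0$ in $L^1_{loc}$, we obtain $\partial_yu_k\to0$ in $L^2_{loc}$. Next insert $X=\xi(y)\chi(z)\partial_{y_i}$, with $\chi=1$ near $0$. The functions $F_k(y)=\int\chi e_k\,dz\ge0$ then satisfy
\[
\Big|\int F_k\nabla\xi\Big|\le o(1)\|\nabla\xi\|_{L^\infty}
\]
uniformly for $\xi$ supported in a fixed ball. Allard's strong constancy lemma \cite{Al} says that nonnegative, $L^1$-bounded functions with this property converge to a constant in $L^1_{loc}$, along a subsequence. Thus $F_k\to\theta$ in $L^1_{loc}$.

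For $|y|<R_k$ put $\bar e_k(y)=\int_{|z|<R_k}e_k\,dz$ and
\[
f_k(y)=|\bar e_k(y)-\theta|+\int_{|z|<R_k}\big(|\partial_yu_k|^2+h_k^q\big)dz ,
\]
and let $f_k=0$ elsewhere. If $R_k\to\infty$ slowly enough, then $\|f_k\|_{L^1}\to0$.

We consider dyadic cubes $Q=I_Q\times J_Q\subset[-1,2)^n\times[-1,1)^2$ of side $\ell(Q)\le1$. Call $Q$ \emph{light} if the concentric ball $\hat Q$ of radius $2m\ell(Q)$ satisfies
\[
\mu_k(\hat Q)\le\tfrac14\omega_n\ve_1\ell(Q)^n ,
\]
and \emph{heavy} otherwise. The maximal light cubes form a disjoint family $\mathcal W_k$, which covers every Lebesgue point of $e_k$ in the region. Let $\ell_k(x)$ be the side of the cube of $\mathcal W_k$ that contains $x$. For $y\in I=[0,1)^n$ define
\begin{gather*}
W_k(y)=\sum_{Q\in\mathcal W_k,\ y\in I_Q}\ell(Q)^{-n}\mu_k(Q),\\
W_k^*(y)=\int\frac{\ell_k(x')\,e_k(x')}{(\ell_k(x')+|y-y'|)^{n+1}}\,dx',\qquad x'=(y',z').
\end{gather*}
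Define $V_k^*$ like $W_k^*$, with $|\partial_yu_k|^2$ in place of $e_k$. Then $W_k\le CW_k^*$, and Fubini's theorem gives
\begin{equation}\label{fubini}
\int_IW_k\to\theta,\qquad\int_IW_k^*\le C\theta+o(1),\qquad\int_IV_k^*\to0 .
\end{equation}
For measurable $Z\subset I$ we also have
\begin{equation}\label{equi}
\int_ZW_k=\sum_{Q\in\mathcal W_k}\mu_k(Q)\frac{|Z\cap I_Q|}{|I_Q|}\le C\int_I\bar e_k\,\mathcal M1_Z\le C\|f_k\|_{L^1}+C\theta|Z|^{1/2}.
\end{equation}

Choose $\eta_k\to0$ with $\|f_k\|_{L^1}+\|V_k^*\|_{L^1(I)}=o(\eta_k)$. Let $Y_k(\Lambda)$ be the set of $y\in I$ which are Lebesgue points of the $L^1$-valued function $y\mapsto e_k(y,\cdot)$ and satisfy
\[
\mathcal Mf_k(y)\le\eta_k,\qquad V_k^*(y)\le\eta_k,\qquad W_k^*(y)\le\Lambda .
\]
Then $|I\setminus Y_k(\Lambda)|\le C\theta/\Lambda+o(1)$.

In Steps 2--4 we fix $\Lambda$ and points $y_k\in Y_k(\Lambda)$, and we pass to subsequences freely. On $\R^2$ we use the measure
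\[
dw_k=\sum_{Q\in\mathcal W_k,\ y_k\in I_Q}1_{J_Q}(z)\Big(\frac1{|I_Q|}\int_{I_Q}e_k(y,z)\,dy\Big)dz .
\]
The squares $J_Q$ in this sum are disjoint, and $w_k(\R^2)=W_k(y_k)\le C\Lambda$.

\medskip\noindent\emph{Step 2: Blow-ups on a good slice.}
Let $z_k$ be bounded and $0<r_k\le1$, and rescale by $r_k$ at $x_k=(y_k,z_k)$. Since $\mathcal Mf_k(y_k)\le\eta_k$, the rescaled energies are locally bounded, and the rescaled $\partial_yu_k$ and $h_k$ tend to zero in $L^2_{loc}$ and $L^q_{loc}$ respectively. So the maps converge weakly to a map $\sigma(z)$. Testing \eqref{adm} with $X=\xi(y,z)\partial_{y_i}$ shows that the energy measures converge to a product $dy\otimes\mathsf m$, and $\mathsf m(\R^2)\le\theta$.

By Corollary \ref{compact}(a), the convergence is strong near every $(y,z)$ with $\mathsf m(\{z\})<\ve_1$. Therefore
\[
\mathsf m=|\nabla\sigma|^2dz+\sum_a\theta_a\delta_a
\]
with finitely many atoms $a$, each of mass $\theta_a\ge\ve_1$. Away from the atoms $\sigma$ is weakly harmonic. By H\'elein's regularity theorem \cite{He} and removal of point singularities \cite{SU}, it extends to a smooth harmonic sphere. We call $(\sigma,\mathsf m)$ the \emph{blow-up at $(z_k,r_k)$}. For fixed $R$,
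\begin{equation}\label{thetalim}
\Theta_k(x_k,Rr_k)\to\int(1-|z|^2/R^2)_+^{n/2}d\mathsf m(z).
\end{equation}
The right side tends to $\mathsf m(\{0\})$ as $R\to0$ and to $\mathsf m(\R^2)$ as $R\to\infty$. Finally, Lemma \ref{monlem} gives, uniformly for $0<r<R\le1$,
\begin{equation}\label{mon3}
\Theta_k(x_k,R)-\Theta_k(x_k,r)=\frac2{\omega_n}\int_{r<\varrho<R}\frac{|\partial_\varrho u_k|^2}{\varrho^n}dv_{g_k}+o(1).
\end{equation}

\medskip\noindent\emph{Step 3: Induction on the bubbles.}
Let $a$ be an atom of the blow-up at $(z_k,r_k)$, and assume that $z_k+r_ka\to0$. We may suppose that the push-forwards of $w_k$ under $z\mapsto(z-z_k)/r_k$ converge. Let $w_a$ be the mass of their limit at $a$.

\smallskip\noindent\textbf{Claim.} \emph{There are finitely many distinct bubbles, with centers $(y_k,z_k+r_ka+o(r_k))$ and radii $o(r_k)$, whose total energy $\mathsf B_a$ satisfies}
\begin{equation}\label{claim}
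\mathsf B_a\le\theta_a,\qquad2w_a\le\theta_a+\mathsf B_a .
\end{equation}

We argue by induction on the integer part of $\theta_a/\ve_1$, and we may assume $a=0$. Choose $\delta>0$ such that there is no other atom in $\{|z|\le\delta\}$. Let $r_k'$ be the smallest $t$ for which
\[
\max_{|z-z_k|\le\delta r_k}\Theta_k((y_k,z),t)=\ve_1/2,
\]
and let the maximum be attained at $z_k'$. Since $y_k$ is a Lebesgue point, the maximum tends to zero as $t\to0$. Together with \eqref{thetalim}, this shows that $r_k'$ exists, is positive, and is $o(r_k)$. By \eqref{mon3}, any limit of $(z_k'-z_k)/r_k$ is an atom, so $z_k'-z_k=o(r_k)$. By \eqref{thetalim}, the blow-up at $(z_k',r_k')$ has nonzero measure and no atoms. Its map is therefore nonconstant.

From now on we use $(y_k,z_k')$ as the origin and write $\Theta_k(r)=\Theta_k(0,r)$. We record the following fact.
\begin{itemize}
\item[(H)] For fixed $j$ and large $k$, every dyadic cube of side $t\in[r_k',1]$ which contains a point $(y,z)$ with $|y|\le jt$ and $|z|\le t$ is heavy.
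\end{itemize}
Indeed, $\hat Q\supset B_{2t}((y,0))$, and $\Theta_k(t)\ge\ve_1/2-o(1)$ by \eqref{mon3}. Along any sequence of such cubes, the blow-up at scale $t$ is invariant in $y$. Hence $\liminf t^{-n}\mu_k(\hat Q)\ge\omega_n\ve_1/2$.

Call a sequence of scales $t_k=o(r_k)$ \emph{essential} if the blow-up at $(z_k',t_k)$ has mass outside the origin. This mass is then at least $\ve_1$. By \eqref{thetalim} and \eqref{mon3}, there are at most $\theta/\ve_1$ essential scales whose mutual ratios tend to $0$ or $\infty$. Start from $r_k'$, and pass to a much larger essential scale along a subsequence as long as this is possible. We reach an essential $t_k$ such that no subsequence has an essential scale $t_k'$ with $t_k\ll t_k'\ll r_k$.

Let $\sigma$ be the map of the blow-up at $(z_k',t_k)$, let $b$ range over its atoms, and put $\theta'=E(\sigma)+\sum_b\theta_b$. By \eqref{mon3}, $\theta'\le\theta_a$. If $t_k=r_k'$, there are no atoms. Otherwise the origin is an atom, by \eqref{mon3}, and there is mass at least $\ve_1$ outside it. In both cases $\theta_b\le\theta_a-\ve_1$ for all $b$, so \eqref{claim} holds for every $b$. The bubbles at the atoms $b$, together with $\sigma$ if it is nonconstant, are distinct. Their total energy is
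\[
\mathsf B_a=E(\sigma)+\sum_b\mathsf B_b\le\theta'\le\theta_a .
\]

Take a compact subset of $\R^2$ containing no atom $b$, and consider the cubes of $\mathcal W_k$ that meet its dilate by $t_k$ in the slice $\{y=0\}$. Their sides are at most $Ct_k$ by (H). They are at least $ct_k$, because the limit measure has bounded density there. By strong convergence, the measures $w_k$ rescaled by $t_k$ therefore converge to $|\nabla\sigma|^2dz+\sum_bw_b\delta_b$.

Choose $t_k\ll\alpha_k\ll\beta_k\ll r_k$, with $\beta_k/\alpha_k$ a power of $2$, where $\alpha_k/t_k$ and $r_k/\beta_k$ tend to infinity so slowly that
\[
\Theta_k(\alpha_k)\to\theta',\qquad\Theta_k(\beta_k)\to\theta_a,\qquad
w_k(\{\alpha_k<|z|<\beta_k\})\to\mathcal N:=w_a-E(\sigma)-\sum_bw_b .
\]
We prove in Step 4 that
\begin{equation}\label{neck}
2\mathcal N\le\theta_a-\theta' .
\end{equation}
Granting this, we obtain
\[
2w_a\le\theta_a-\theta'+2E(\sigma)+\sum_b(\theta_b+\mathsf B_b)=\theta_a+\mathsf B_a ,
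\]
which proves the Claim.

\medskip\noindent\emph{Step 4: The neck.}
Let $A_j(r)=\{x=(y,z):|x|<jr,\ |z|>r/j\}$. Since there is no essential scale on the neck,
\begin{equation}\label{noess}
\sup_{\alpha_k\le r\le\beta_k}r^{-n}\mu_k(A_j(r))\to0\qquad\text{for each fixed }j .
\end{equation}
It follows that for fixed $j$ and large $k$,
\begin{equation}\label{size}
\frac{|z|}{12m}\le\ell_k(x)\le|z|\qquad\text{for }x\in A_j(r),\ \alpha_k\le r\le\beta_k .
\end{equation}
The upper bound comes from (H). For the lower bound, take the dyadic cube containing $x$ whose side lies in $(|z|/12m,|z|/6m]$. It has $\hat Q\subset A_{2j}(r)$, so it is light by \eqref{noess}. The constants in \eqref{size} do not depend on $j$.

For $\alpha_k\le r\le\beta_k$ define
\begin{align*}
\mathsf N_k(r)&=w_k(\{r<|z|<2r\}),\\
\mathsf R_k(r)&=\frac1{\omega_n}\int_{r<\varrho<2r}\frac{|\partial_\varrho u_k|^2}{\varrho^n}dv_{g_k},\\
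\mathsf P_k^j(r)&=\int_{A_j(r)}\frac{r|z|}{(r+|x|)^{n+2}}\,e_k\,dx,\\
\mathsf T_k^j(r)&=r^{-n}\int_{A_j(r)}|\partial_yu_k|^2dx+\eta_k^{1/q}r^{2-2/q}.
\end{align*}
We show that for every $\ve>0$ there is $j$ such that, for all large $k$ and all $r\in[\alpha_k,\beta_k]$,
\begin{equation}\label{onescale}
\mathsf N_k(r)\le\mathsf R_k(r)+\ve\,\mathsf P_k^j(r)+j\,\mathsf T_k^j(r).
\end{equation}

Suppose not. Then for each $j$ the inequality fails for some $r$ and some $k=k_j$, which we may take as large as we like. Let $\delta_j^2>0$ be its left side. By \eqref{noess} and \eqref{size}, $\delta_j\to0$. Consider $v_j=(u_k(r\,\cdot)-c_j)/\delta_j$, with suitable constants $c_j$.

Since $\mathsf P_k^j(r)\le\delta_j^2/\ve$, the $v_j$ are locally bounded in $W^{1,2}$ on $\{z\ne0\}$. Since $\mathsf T_k^j(r)\le\delta_j^2/j$, we have $\partial_yv_j\to0$ there, and the rescaled $h_k$ is $o(\delta_j^2)$ in $L^q_{loc}$. By Corollary \ref{compact}(b), $v_j$ converges strongly in $W^{1,2}_{loc}(\{z\ne0\})$ to a harmonic function $v(z)$. Integrating the weight in $\mathsf P_k^j$ over $y$, we find
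\[
\int_{\R^2}\frac{|z|}{(1+|z|)^2}|\nabla v|^2dz<\infty .
\]
This excludes all the modes $|z|^{\pm i}$, $i\ge1$, from the Fourier expansion of $v$. Hence $v=c\log|z|+c'$ with $c,c'\in\R^K$. By \eqref{size} and strong convergence,
\[
1=\lim\delta_j^{-2}\mathsf N_k(r)=\int_{1<|z|<2}|\nabla v|^2dz=2\pi|c|^2\log2 .
\]
On the other hand, the radial derivative of $v$ in $\R^m$ is $c/|x|$, and $m\omega_m=2\pi\omega_n$. So Fatou's lemma gives
\[
\liminf\delta_j^{-2}\mathsf R_k(r)\ge\frac{|c|^2}{\omega_n}\int_{1<|x|<2}\frac{dx}{|x|^m}=2\pi|c|^2\log2=1 .
\]
Since $c\ne0$, we also have $\liminf\delta_j^{-2}\mathsf P_k^j(r)>0$. This contradicts the failure of \eqref{onescale}.

Now sum \eqref{onescale} over $r=\alpha_k,2\alpha_k,\dots,\beta_k/2$. The left side tends to $\mathcal N$. By \eqref{mon3}, $\sum\mathsf R_k(r)\to(\theta_a-\theta')/2$. For the last two terms we use \eqref{size} and the dyadic sum $\sum_rr(r+|x|)^{-n-2}\le C|x|^{-n-1}$. For large $k$ these give
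\[
\sum\mathsf P_k^j(r)\le CW_k^*(y_k)\le C\Lambda,\qquad
\sum\mathsf T_k^j(r)\le C_jV_k^*(y_k)+C\eta_k^{1/q}\to0,
\]
where $C$ is independent of $j$. Thus $\mathcal N\le(\theta_a-\theta')/2+C\Lambda\ve$ for every $\ve>0$. This proves \eqref{neck}.

\medskip\noindent\emph{Step 5: Conclusion.}
Return to the original coordinates. The blow-up at $(z_k,r_k)=(0,1)$ has $\mathsf m=\theta\delta_0$. For fixed $\delta>0$, the cubes of $\mathcal W_k$ meeting $\{|z|>\delta\}$ have side at least $c\delta$ when $k$ is large, so $w_k(\{|z|>\delta\})\to0$. By the Claim, every sequence $y_k\in Y_k(\Lambda)$ has a subsequence carrying distinct bubbles whose total energy $\mathsf B$ satisfies
\begin{equation}\label{final}
\mathsf B\le\theta,\qquad2\lim W_k(y_k)\le\theta+\mathsf B .
\end{equation}
In particular $\limsup_k\sup_{Y_k(\Lambda)}W_k\le\theta$. Apply \eqref{equi} with $Z=I\setminus Y_k(\Lambda)$ and let $\Lambda\to\infty$. We get $\int_I(W_k-\theta)_+\to0$. Since $\int_IW_k\to\theta$ by \eqref{fubini}, it follows that $W_k\to\theta$ in $L^1(I)$. For a large fixed $\Lambda$ we can therefore choose $y_k\in Y_k(\Lambda)$ with $W_k(y_k)\to\theta$. Then \eqref{final} gives $\mathsf B=\theta$.
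\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{hk}, Lemma \ref{rect} and Proposition \ref{key} apply to $u_k=\phi_k$. They give \eqref{defect} and \eqref{identity}. In particular $\theta\ge\ve_1$ a.e.\ on $S$, so $\cH^n(S)<\infty$. The rescaled spinors $(r_k^l)^{1/2}\psi_k$ tend to zero in $L^4_{loc}$, since $|\psi_k|^4\le Ch_k$ and the rescaled $h_k$ tend to zero.

By Rellich's theorem and the $L^p$ bound, $\psi_k\to\psi$ in $L^4_{loc}$. Hence the Dirac equation and the term $\mathcal R(\phi_k,\psi_k)$ pass to the limit. The distribution
\[
\zeta=\Delta_g\phi+A(\phi)(d\phi,d\phi)-\mathcal R(\phi,\psi)
\]
is then a measure with $|\zeta|\le C\nu$. Every compact $S'\subset S$ has finite $\cH^{m-2}$ measure, and hence zero $W^{1,2}$-capacity. So there are cut-off functions $0\le\chi_j\le1$, equal to $1$ on $S'$ and with supports shrinking to $S'$, which tend to zero in $W^{1,2}$. Testing with them gives $\zeta(S')=0$. Thus $\zeta=0$, and $(\phi,\psi)$ is weakly Dirac-harmonic.
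\end{proof}

\section{Failure of the energy identity for $p=4$}

If $(\sigma,\xi)$ is a Dirac-harmonic map from $\S^2$ to the round $\S^2$, then $\sigma$ is harmonic by a theorem of Yang \cite{Ya}. Therefore $E(\sigma)\in8\pi\mathbb Z$. Let $T^n=(\R/2\pi\mathbb Z)^n$, with the spin structure that admits parallel spinors.

\begin{thm}\label{counter}
Let $m\ge3$ and $M=\S^2\times T^{m-2}$. There are smooth Dirac-harmonic maps $(\phi_k,\psi_k)$ from $M$ to $\S^2$, with $\int_M(|d\phi_k|^2+|\psi_k|^4)$ bounded, which converge weakly to a constant map with zero spinor and satisfy
\[
|d\phi_k|^2dv_g\rightharpoonup\mathsf m\otimes dy,\qquad8\pi<\mathsf m(\S^2)<16\pi .
\]
The limit measure is not of the form $\theta\,\cH^{m-2}\res S$ with $S$ rectifiable and $\theta$ a sum of energies $E(\sigma)$ of Dirac-harmonic spheres $(\sigma,\xi)$.
\end{thm}

The solutions rotate rapidly along one circle factor. We find them by minimizing the energy among equivariant maps which carry a harmonic spinor; the size of the spinor is the Lagrange multiplier. Constrained minimization was used to produce coupled solutions on tori by Jost and Zhu \cite{JZ}.

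Write the metric of the sphere $\S^2_R$ of radius $R\ge1$ as $dr^2+f(r)^2d\vartheta^2$, with $f=R\sin(r/R)$. A \emph{profile} is a continuous, locally $W^{1,2}$ function $\rho$ on $[0,\pi R]$ which vanishes at both ends and has finite energy
\[
\cE(\rho)=\int_0^{\pi R}\big(f\rho'^2+(f^{-1}+f)\sin^2\rho\big)dr .
\]
Put $U=1-\cos\rho$. For a parameter $c\in(1/2,1)$ consider the real system
\begin{equation}\label{ode}
F'=aF+bG,\qquad G'=bF-aG,\qquad a=\frac{1/2-U}f,\qquad b=c-U .
\end{equation}
The quantities $W=F^2+G^2$, $X=F^2-G^2$ and $Y=2FG$ satisfy
\begin{equation}\label{XY}
X'=2aW,\qquad Y'=2bW,\qquad W^2=X^2+Y^2 .
\end{equation}
A solution is \emph{regular} at an endpoint if $W=O(f)$ there. A \emph{zero mode} is a solution which is regular at both ends and normalized by $\int W=1$. The reflection $r\mapsto\pi R-r$, $(F,G)\mapsto(G,-F)$ exchanges the two ends.

From $f\rho'^2+f^{-1}\sin^2\rho\ge2|U'|$ we get
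\begin{equation}\label{bps}
\cE(\rho)\ge4\max U+\int f\sin^2\rho .
\end{equation}
Suppose $\cE(\rho)\le8-\delta$. Then $U\le2-\delta/4$, so $|\rho|<\pi$ and $U\le C_\delta\sin^2\rho$. Using also $|(fU)'|\le U+f|U'|$, we obtain
\begin{equation}\label{Ubound}
\int(f^{-1}+f)U\le C_\delta,\qquad fU\le C_\delta .
\end{equation}
Let $P>0$ solve $P'=2aP$. By \eqref{Ubound}, $P$ can be normalized to be uniformly comparable to $r$ on $(0,1]$. With $F=P^{1/2}\xi$ and $G=P^{-1/2}\eta$, the solutions regular at $0$ are those of the Volterra system
\begin{equation}\label{volt}
\xi(r)=\xi(0)+\int_0^rbP^{-1}\eta,\qquad\eta(r)=\int_0^rbP\xi .
\end{equation}
They form a one-dimensional space, and $W$ is uniformly comparable to $\xi(0)^2r$ on a fixed neighborhood of $0$. Away from the ends, the coefficients of \eqref{ode} are bounded. Hence every zero mode satisfies, uniformly in $R$ and $c$,
\begin{equation}\label{Wbound}
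W\le C_\delta f,\qquad\int UW=c .
\end{equation}
The second identity comes from integrating $Y'=2bW$.

\begin{lem}\label{window}
There are a rational $c\in(1/2,1)$ and $\delta>0$ such that, for all large $R$, the infimum of $\cE$ over profiles with a zero mode lies in $[4+\delta,8-2\delta]$.
\end{lem}

\begin{proof}
\emph{Lower bound.} If $\rho$ has a zero mode and $\cE(\rho)\le5$, then \eqref{Wbound} gives $\max U\ge c$ and $\int f\sin^2\rho\ge c_0$, with an absolute constant $c_0>0$. By \eqref{bps}, $\cE(\rho)\ge4c+c_0$. We fix a rational $c\in(1/2,1)$ with $4c+c_0>4$.

\emph{Upper bound.} For small $\ve$ and $0\le t\le\ve$ define $\rho_t$, supported in $[0,1]$, by
\[
\tan(\rho_t/2)=\min\{r/\ve^2,\ t(r^{-1}-r)_+\}.
\]
We first compute with $f=r$. We have $\tan^2(\rho_t/2)\le1/\ve$ and $\sin\rho_t\le\min(1,2\ve/r)$. The quantity $|\rho_t'|-r^{-1}\sin\rho_t$ vanishes on the first branch and lies in $[0,4\ve]$ on the second. Therefore
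\[
\cE(\rho_t)=4\max U+\int r\Big(|\rho_t'|-\frac{\sin\rho_t}r\Big)^2+\int r\sin^2\rho_t\le\frac8{1+\ve}+C\ve^2\log\frac1\ve<8 .
\]

Consider the solution of \eqref{volt} with $\xi(0)=1$. For $t=0$, both $F$ and $G$ are positive at $r=1$. We claim that for $t=\ve$ and small $\ve$ both are negative there.

The two branches meet at $r_0=\ve^{3/2}(1+o(1))$. On $(0,r_0]$ we may take $P=\ve^4r(\ve^4+r^2)^{-2}$. Then
\[
\int_0^{r_0}P\to\frac12,\qquad r_0P(r_0)\to0,\qquad\int_0^{r_0}\Big(P(r)^{-1}\int_0^rP\Big)dr=O(\ve^2).
\]
Thus $\xi\to1$ uniformly on $(0,r_0]$. Since $(rP)'=2(1-U)P$, it follows that $\eta(r_0)\to-(1-c)/2$.

Fix $T$, and for $r_0\le r\le T\ve$ put $x=r/\ve$. In this range
\[
U=\frac2{1+x^2}+O(r^2),\qquad P=(1+o(1))\,\ve\,\frac{(1+x^2)^2}{x^3}.
\]
So over this range $\int P\,dr=O(\ve)$ and $\int P^{-1}dr=O(1)$. Hence $\eta\to-(1-c)/2$ uniformly there, and
\[
\xi(T\ve)\to1-\frac{1-c}2\int_0^T\Big(c-\frac2{1+x^2}\Big)\frac{x^3\,dx}{(1+x^2)^2}.
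\]
Choose $T$ so large that this limit is negative and $2/(1+T^2)<c$. Then $b>0$ for $r\ge T\ve$, so $\xi$ and $\eta$ remain negative. This proves the claim.

Now fix $\ve$. Since $f/r\to1$ uniformly on $(0,1]$ as $R\to\infty$, the two sign conditions persist for large $R$, and so does a bound $\cE(\rho_t)\le8-2\delta$. On $[1,\pi R)$, a nonzero solution $(F^+,G^+)$ regular at $\pi R$ can be chosen independent of $t$. Its $Y$ increases to $0$, so $F^+G^+<0$ at $r=1$. The Wronskian $GF^+-FG^+$ is continuous in $t$ and has opposite signs at $t=0$ and $t=\ve$. Where it vanishes, $\rho_t$ has a zero mode.
\end{proof}

\begin{lem}\label{minimizer}
For all large $R$ there are a profile $\rho_R$ with $0<\rho_R<\pi$ in the interior and $4+\delta\le\cE(\rho_R)\le8-\delta$, a zero mode of $\rho_R$, and a number $\Lambda_R$ such that $\rho=\rho_R$ solves
\begin{equation}\label{ELrho}
-2(f\rho')'+2(f^{-1}+f)\sin\rho\cos\rho=\Lambda_R\sin\rho\,(X-Y/f).
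\end{equation}
Every sequence $R\to\infty$ has a subsequence along which $\Lambda_R$ is bounded.
\end{lem}

\begin{proof}
Take a minimizing sequence in Lemma \ref{window}; we may assume $\rho\ge0$. A subsequence converges locally uniformly on $(0,\pi R)$. The limit has finite energy and stays uniformly below $\pi$, so it vanishes at the ends. By \eqref{Wbound} the zero modes converge to a zero mode. Thus a minimizer $\rho_R$ exists.

Under perturbations $\zeta\in C_c^\infty(0,\pi R)$ of $\rho_R$, the constraint is the vanishing of the Wronskian of the two solutions which agree with $(F,G)$ near $0$ and near $\pi R$. Denote derivatives in the direction $\zeta$ by dots. Since $(F\dot G-G\dot F)'=\dot bX-\dot aY$, the derivative of the Wronskian is, up to sign,
\begin{equation}\label{dW}
\int\sin\rho\,(X-Y/f)\,\zeta\,dr .
\end{equation}
For a nonzero solution of \eqref{ode}, the function $X-Y/f$ cannot vanish on an interval. Otherwise \eqref{XY} would give $f'X=(2c-1)W$ and $W^2=(1+f^2)X^2$ there. Then $f'^2=(2c-1)^2(1+f^2)$, which is impossible on an interval both for $f=R\sin(r/R)$ and for $f=r$. As $\rho_R\not\equiv0$, the functional \eqref{dW} is nonzero, and the multiplier rule gives \eqref{ELrho}. It follows that $\rho_R$ is smooth in the interior, and it is positive there by uniqueness for this ODE.

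By \eqref{Ubound} and \eqref{Wbound}, after a reflection if necessary, we have $\int_0^{C}UW\ge c/4$ with $C$ independent of $R$. As $R\to\infty$, a subsequence of $(\rho_R,F,G)$ converges locally uniformly on $(0,\infty)$. The limit solves \eqref{ode} with $f=r$, and $UW\not\equiv0$. By the previous paragraph there is a fixed $\zeta$ for which \eqref{dW} has a nonzero limit. Testing \eqref{ELrho} with this $\zeta$ bounds $\Lambda_R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Let first $m=3$. We work on $\S^2_R\times\R$ with the frame $e_1=\partial_r$, $e_2=f^{-1}\partial_\vartheta$, $e_3=\partial_y$. Away from the poles, spinors are $\mathbb C^2$-valued functions which are antiperiodic in $\vartheta$. The vector $e_j$ acts by $-i\sigma_j$, where the $\sigma_j$ now denote the Pauli matrices, and
\[
\ds=e_1\cdot\Big(\partial_r+\frac{f'}{2f}\Big)+e_2\cdot f^{-1}\partial_\vartheta+e_3\cdot\partial_y .
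\]
(The opposite convention for Clifford multiplication only interchanges the two choices of sign below.) On the target use polar coordinates $(\rho,\chi)$ about the north pole. Away from the south pole, the complexified tangent bundle has a smooth unit section $\epsilon$ with $\nabla\epsilon=-iU\,d\chi\otimes\epsilon$. For $\psi=\Psi\otimes\epsilon(\phi)$, the integrand of $L$ has real part
\[
|d\rho|^2+\sin^2\rho\,|d\chi|^2+\operatorname{Re}\la\Psi,\ds\Psi\ra+U\,d\chi(J),\qquad J=-\sum_j\la\Psi,\sigma_j\Psi\ra e_j .
\]
When $\D\psi=0$, the map equation is obtained by varying $\phi$ with $\Psi$ fixed. So \eqref{EL} becomes
\begin{gather*}
\ds\Psi=iU\,d\chi\cdot\Psi,\qquad\dv\big(2\sin^2\rho\,\nabla\chi+UJ\big)=0,\\
-2\Delta\rho+2\sin\rho\cos\rho\,|d\chi|^2+\sin\rho\,d\chi(J)=0 .
\end{gather*}
With the upper signs if $\Lambda_R\ge0$ and the lower signs otherwise, put
\[
\rho=\rho_R(r),\qquad\chi=\vartheta\pm y,\qquad
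\Psi=|\Lambda_R|^{1/2}f^{-1/2}e^{i(\vartheta/2\pm cy)}\begin{pmatrix}F\\ \mp iG\end{pmatrix}.
\]
The first equation becomes $(-i\sigma_1\partial_r+a\sigma_2\pm b\sigma_3)(F,\mp iG)^T=0$, which is \eqref{ode}. We have $J=|\Lambda_R|f^{-1}(\pm Ye_2-Xe_3)$. The second equation holds because the vector field in it has no $e_1$ component and its coefficients depend only on $r$. Since $d\chi(J)=-\Lambda_Rf^{-1}(X-Y/f)$, the third equation is \eqref{ELrho}.

The map $\phi$ is continuous with locally finite energy, and $\psi$ is bounded by \eqref{Wbound}. The two polar lines have zero capacity, so \eqref{EL} holds weakly across them. A continuous weak solution of a system with $|\Delta\phi|\le C(1+|d\phi|^2)$ is of class $C^{1,\alpha}$ (see \cite{Gi}). Bootstrapping in \eqref{EL} shows that $(\phi,\psi)$ is smooth.

Let $R\to\infty$ through integers for which $cR$ is an integer and $\Lambda_R$ is bounded. Shrink the domain by the factor $R$ and multiply $\psi$ by $R^{1/2}$. This gives Dirac-harmonic maps $(\phi_R,\psi_R)$ on $\S^2\times T^1$. For $m>3$ we extend them independently of the remaining variables, with $\Psi$ taking values in an irreducible submodule for the Clifford action of $e_1,e_2,e_3$. On each sphere $\S^2\times\{y\}$, \eqref{Wbound} gives
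\[
\int|d\phi_R|^2=2\pi\cE(\rho_R),\qquad\int|\psi_R|^4=2\pi\Lambda_R^2\int\frac{W^2}f\,dr\le C,\qquad\int|\psi_R|^2=\frac{2\pi|\Lambda_R|}R .
\]
Thus $\psi_R\rightharpoonup0$. By \eqref{Ubound}, $\phi_R$ converges almost everywhere to the north pole. The energy densities do not depend on $y$, so a subsequence of them converges to $\mathsf m\otimes dy$, with $8\pi<\mathsf m(\S^2)<16\pi$.

Suppose that this measure were $\theta\,\cH^n\res S$, with $S$ rectifiable and $\theta\in8\pi\mathbb N$. Its $n$-density at $(z,y)$ is $\mathsf m(\{z\})$. So $\mathsf m$ would be purely atomic, with masses in $8\pi\mathbb N$. This contradicts $8\pi<\mathsf m(\S^2)<16\pi$.
\end{proof}

\begin{rem}
Theorems \ref{main} and \ref{counter} settle the question in the scale of Lebesgue spaces. We do not know whether the energy identity holds for $m\ge3$ under the intermediate assumption that the $|\psi_k|^4$ are equi-integrable.
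\end{rem}

\end{document}
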